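\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\dist}{\mathrm{dist}}
\newcommand{\lra}{\leftrightarrows}
\newcommand{\Ot}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Trim}{\mathrm{Trim}}
\newcommand{\Core}{\mathrm{Core}}
\newcommand{\Mid}{\mathrm{Mid}}
\newcommand{\Cl}{\mathrm{Cl}}

\title{Roundtrip Spanners and Tree Covers of Optimal Stretch\\ in $m^{1+\eps}$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Thorup and Zwick [STOC'01; JACM'05] construct a tree cover of stretch $2k-1$ and overlap $O(kn^{1/k})$ for an undirected graph in $O(kmn^{1/k})$ time. Chechik and Lifshitz recently achieved the same tradeoff for roundtrip distances in directed graphs, in $\Ot(\min\{mn,n^{5/2}\})$ time. For $k\ge3$, all known time bounds for this tradeoff are at least $n^2$, even on sparse graphs. The faster algorithms that are known guarantee only stretch $O(k\log k)$.

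We construct a $k$-strong tree cover of a weighted directed graph, and hence a $(2k-1)$-roundtrip spanner, in expected time
\[
\Ot\Bigl(m\cdot n^{O(\sqrt{\log k/k})}\Bigr).
\]
Each vertex lies in $O(k(n^{1/k}+\log n))$ tree-pairs in expectation. Thus, for every $\eps>0$ and every sufficiently large constant $k$, the Thorup--Zwick tradeoff is attained in directed graphs in $\Ot(m^{1+\eps})$ time. For growing $k$ the time is almost linear. The same preprocessing bound holds for path-reporting distance oracles and compact routing schemes.
\end{abstract}

\section{Introduction}

A \emph{tree cover} represents the distances of a graph by a family of trees, with every vertex appearing in few of them. Building on sparse covers~\cite{AP90}, Thorup and Zwick (TZ)~\cite{TZ05} gave a cover of stretch $2k-1$ with $O(kn^{1/k})$ trees per vertex for every weighted undirected graph. It yields spanners, distance oracles and routing schemes, and for fixed $k$ its size is optimal under Erd\H{o}s's girth conjecture. It is also fast to build. The construction takes $O(kmn^{1/k})$ expected time, which tends to linear as $k$ grows.

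One-way distances in directed graphs have no sparse representation of this kind. Cowen and Wagner~\cite{CW04} therefore proposed the \emph{roundtrip distance} $\dist_G(u\lra v)=\dist_G(u\to v)+\dist_G(v\to u)$. Research on it has followed two lines.

The first line optimizes stretch. Roditty, Thorup, and Zwick~\cite{RTZ08} obtained stretch $2k+\eps$ with $\Ot(n^{1+1/k}/\eps)$ edges, and Cen, Duan, and Gu~\cite{CDG20} obtained spanners of stretch $2k-1$. Chechik and Lifshitz~\cite{CL26} then extended the TZ cover itself. Their \emph{$k$-strong tree cover} has expected overlap $O(kn^{1/k})$ and gives roundtrip stretch $2k-1$. It takes $\Ot(mn)$ time, or $\Ot(n^{5/2})$ time for $k\ge4$.

The second line optimizes time. Pachocki et al.~\cite{PRSTV18} obtained stretch $O(k\log n)$ with $\Ot(n^{1+1/k})$ edges in $\Ot(mn^{1/k})$ time. Chechik, Liu, Rotem, and Sidford~\cite{CLRS20} reduced the stretch to $O(k\log k)$ in $\Ot(m^{1+1/k})$ time. The two lines have met only at $k=2$, where Harbuzova et al.~\cite{HJVX24} build a $3$-roundtrip spanner in $\Ot(m\sqrt n)$ time.

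\paragraph{Main problem.}
Harbuzova et al.\ asked how fast a roundtrip spanner with the optimal tradeoff can be built. For $k\ge3$ no bound below $n^2$ was known. For large $k$, none was known even for stretch $O(k)$ with $\Ot(n^{1+1/k})$ edges. Can the optimal tradeoff be reached in time that tends to linear as $k$ grows, as it can in undirected graphs?

\subsection{Our Results}

We answer this question affirmatively. Throughout, $2\le k\le\log n$, edge weights lie in $\{0\}\cup[1,W]$, and $\Ot$ hides factors polylogarithmic in $nW$.

\paragraph{Strong tree covers.}
A collection of tree-pairs is \emph{$k$-strong}~\cite{CL26} if for every ordered pair $(u,v)$, one of its members $T$ satisfies
\[
\dist_T(u\to v)\le\dist_G(u\to v)+(k-1)\dist_G(u\lra v).
\]

\begin{theorem}[Fast $k$-Strong Tree Cover]\label{thm:main}
There is a randomized algorithm with expected running time $\Ot(mn^{O(\sqrt{\log k/k})})$ whose output is, with high probability, a $k$-strong tree cover of the input graph. The expected number of tree-pairs containing any given vertex is $O(k(n^{1/k}+\log n))$.
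\end{theorem}

The stretch is exactly that of~\cite{CL26}. The overlap is also the same, $O(kn^{1/k})$, whenever $k\le\log n/\log\log n$, and it does not depend on $W$. For polynomially bounded weights and any $k=\omega(1)$, the running time is $m^{1+o(1)}$.

\paragraph{Spanners and path-reporting distance oracles.}
The cover gives the following at once. Table~\ref{tab:results} compares the spanner with earlier ones.

\begin{corollary}\label{cor:spanner}
Within the time of Theorem~\ref{thm:main} one can construct a $(2k-1)$-roundtrip spanner and a path-reporting distance oracle with $k$-strong stretch. Both are correct with high probability and have expected size $O(kn(n^{1/k}+\log n))$. The expected query time is $O(k(n^{1/k}+\log n))$.
\end{corollary}

\begin{table}[h]
\centering
\begin{tabular}{lll}
\hline
Reference & Stretch & Time\\
\hline
\cite{PRSTV18} & $O(k\log n)$ & $\Ot(mn^{1/k})$\\
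\cite{CLRS20} & $O(k\log k)$ & $\Ot(m^{1+1/k})$\\
\cite{CDG20} & $2k-1$ & $\Ot(mn)$\\
\cite{HJVX24}, $k=2$ & $3$ & $\Ot(m\sqrt n)$\\
\cite{CL26}, $k\ge4$ & $2k-1$ & $\Ot(\min\{mn,n^{5/2}\})$\\
This paper & $2k-1$ & $\Ot(mn^{O(\sqrt{\log k/k})})$\\
\hline
\end{tabular}
\caption{Roundtrip spanners with $\Ot(n^{1+1/k})$ edges.}\label{tab:results}
\end{table}

\paragraph{Compact routing.}
A variant of the cover lets each destination name $k$ tree-pairs that serve all sources.

\begin{theorem}[Fast Compact Routing]\label{thm:routing}
In $\Ot(mn^{O(\sqrt{\log k/k})})$ expected time one can construct a labeled routing scheme with tables of $\Ot(n^{1/k})$ words and labels of $\Ot(1)$ words, and a path-reporting distance oracle with size $\Ot(n^{1+1/k})$ and query time $O(k)$. Both have $(2k-1)$-strong stretch. The guarantees hold with high probability.
\end{theorem}

The resulting roundtrip stretch is $4k-3$. The scheme of~\cite{CL26} has stretch $4k-5$, with $\Ot(n^{5/2})$ preprocessing time.

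\paragraph{What remains open.}
We do not reach the undirected time $\Ot(mn^{1/k})$, and the question of~\cite{CLRS20} whether stretch $O(k)$ is possible in that time stays open. The constant in our exponent is not optimized, so the improvement applies once $k$ exceeds an absolute constant. Unlike~\cite{CL26}, our algorithm is Monte Carlo and its running time depends polylogarithmically on $W$.

\subsection{Related Work}

\paragraph{Roundtrip emulators and oracles.}
If edges outside $G$ are allowed, stretch $2k-1$ is possible in $O(kn^2\log n)$ time for $k\ge3$~\cite{HJVX24}. A $3$-roundtrip distance oracle can be built in $\Ot(m\sqrt n)$ time~\cite{CL26b}. These results rest on the elimination technique of~\cite{CL21}.

\paragraph{Directed decompositions.}
Seymour's ball growing~\cite{Sey95} underlies the covers of~\cite{CLRS20} and the directed low-diameter decompositions of~\cite{BFHL25}. Haeupler et al.~\cite{HHWZ25} give decompositions of sublogarithmic diameter, with a loss that depends on $\log\log n$. Section~\ref{sec:partition} is a partition version of the cover of~\cite{CLRS20}, using the random order of~\cite{CKR01}. Its ideas are due to those papers. We prove it because we need disjoint pieces and a guarantee for each individual cycle.

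\paragraph{Undirected graphs.}
Baswana and Sen~\cite{BS07} build spanners by growing clusters one step per level, and our regions grow in a similar way. Wulff-Nilsen~\cite{WN12} preprocesses undirected oracles in $O(\sqrt k\,m+kn^{1+O(1/\sqrt k)})$ time. His method starts from a linear-time spanner construction with optimal stretch, which is not available for directed graphs.

\section{Preliminaries}

Let $G=(V,E,\omega)$ be a directed graph with $V=\{1,\dots,n\}$ and $m\ge n$ edges. We assume $W\le2^n$, and $\log$ is base $2$. For $X\subseteq V$, we write $\dist_X$ for distances in the induced subgraph $G[X]$; they are infinite if an endpoint is outside $X$. Let $\vol(X)=\sum_{v\in X}(1+\deg v)$, counting both incoming and outgoing edges. The letter $c$ denotes a sufficiently large constant. \emph{With high probability} means with failure probability $n^{-\Omega(c)}$. All costs below are at most a fixed polynomial, so failure events do not affect our bounds on expectations.

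\paragraph{Tree-pairs and cycles.}
A \emph{tree-pair} is the union of an in-tree and an out-tree of $G$ with a common root. The \emph{overlap} of a vertex is the number of tree-pairs containing it. Stretch guarantees concern only pairs with finite roundtrip distance. For each such ordered pair $(u,v)$, fix a shortest $u\to v$ path and a shortest $v\to u$ path. Their concatenation is a closed walk, which we call the \emph{cycle} of $(u,v)$. We write $C\subseteq X$ if all vertices of the cycle $C$ are in $X$.

\subsection{The Chechik--Lifshitz Blueprint}

The construction of~\cite{CL26} samples $V=A_0\supseteq A_1\supseteq\dots\supseteq A_{k-1}\supseteq A_k=\emptyset$. For $1\le i<k$, each vertex of $A_{i-1}$ enters $A_i$ independently with probability $n^{-1/k}$. A vertex of $A_i\setminus A_{i+1}$ is a \emph{center of level $i$}.

Levels are processed from the top. The radius $R_i(v)$ is essentially the smallest roundtrip distance found from $v$ to a center of level at least $i$. The cluster of a level-$i$ center $w$ starts as all of $V$. For $j=k-1,\dots,i+1$, it drops the vertices $v$ whose roundtrip distance to $w$ inside the current cluster is at least $R_j(v)$. Section~\ref{sec:cover} adapts this filtering and its analysis, and repeats all the arguments that we need.

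\section{Technical Overview}

\subsection{Why the Known Constructions Are Slow}

An undirected TZ cluster is found by a Dijkstra search that scans only the cluster's own edges. A directed search cannot tell whether a vertex it has reached has a short path back. It may therefore explore far more than the cluster. This is why the clusters of~\cite{CL26} start from $V$.

We replace $V$ by a small \emph{region} around each center. The stretch proof needs the following closure property: if $x$ is within roundtrip distance $ir$ of $w$, and $C$ is a cycle of length $r$ through $x$, then the region of $w$ contains $C$. Fast decompositions do provide \emph{pieces} that contain $C$, but their diameter is $sr$ for a large $s$. Paying this diameter at every level would multiply the stretch by $s$.

\subsection{Regions and Rich Vertices}

We use the pieces only to decide where to search. In round $h$, the region of $w$ absorbs the pieces that meet it within roundtrip distance $hr$ of $w$. Distances are then recomputed exactly inside the enlarged region, and the next round grows only from vertices within distance $(h+1)r$. The diameters of the pieces therefore do not accumulate.

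The danger is that one vertex $y$ is absorbed by too many regions. However, the root of each of these regions is within distance $(h+s)r$ of $y$. Suppose there are about $n^{(h+J)/k}\log n$ such roots, where $J$ is somewhat larger than $s$. Then one of them is sampled into $A_{h+J}$, and $y$ has a center of level at least $h+J$ within distance $(h+J-1)r$. We call $y$ \emph{rich}. A cycle through a rich vertex is handled at a higher level, so $y$ can be excluded from the rest of the round.

This limits the work per vertex to about $n^{J/k}$ searches for each partition. Pieces of diameter $s=O(\kappa\log\kappa)$ require $n^{O(1/\kappa)}$ partitions. Balancing $s/k$ against $1/\kappa$ gives the exponent $\sqrt{\log k/k}$.

\subsection{Recovering the Exact Tradeoff}

The regions overlap too much to be output, and they are built at rounded scales. Running the filters inside them removes both losses, but raises two difficulties.

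First, the overlap analysis needs the regions to be independent of the sampled hierarchy. We therefore define a region for \emph{every} vertex, implicitly, and compute only those that are requested.

Second, a filter could cut the path from a rich vertex to its center. We therefore protect from filtering the part of each region that was built $J$ rounds earlier. These parts are sparse enough to add only $O(\log n)$ overlap per level.

\section{Partitions That Preserve a Short Cycle}\label{sec:partition}

\begin{lemma}\label{lem:partition}
Let $\kappa=O(\log n)$ be a positive integer and let $\Lambda=n^{1/\kappa}$. There are an integer $s=O(\kappa\log(2\kappa))$, a number $\Gamma=O((4\kappa+2)^\kappa\Lambda^2\log^2n)$, and a randomized algorithm with the following guarantee. Given $U\subseteq V$ and $\rho>0$, it outputs in $\Ot(m\Lambda^2)$ time disjoint subsets of $U$, called \emph{pieces}, such that:
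\begin{enumerate}
\item every piece $P$ satisfies $\dist_P(x\lra y)\le s\rho$ for all $x,y\in P$;
\item any given closed walk in $G[U]$ of length at most $\rho$ lies inside one piece with probability at least $1/\Gamma$.
\end{enumerate}
\end{lemma}

\subsection{Construction}

Rescale the weights so that $\rho=1$. Define radii by $t_\kappa=0$ and $t_{j-1}=t_j+2\lceil\kappa/j\rceil$. Put
\[
\Delta=t_0=O(\kappa\log(2\kappa)),\qquad s=8\Delta+2,\qquad M=\lceil c\Lambda\ln n\rceil.
\]
The recursive procedure $\textsc{Split}(Y,a)$ receives a nonempty set $Y$ with $|Y|\le\Lambda^a$. We start with $\textsc{Split}(U,\kappa)$. If $a=0$, the procedure outputs the singleton $Y$. Otherwise it performs steps $0,\dots,a$ and then makes one random choice.

\paragraph{Step $0$.}
Draw a list $S_0$ of $M$ independent uniform vertices of $Y$, and compute the distances to and from them in $G[Y]$. Let
\[
Y_1=\{u\in Y:\dist_Y(p\lra u)>4\Delta\text{ for all }p\in S_0\}.
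\]
Let $\Phi$ consist of the zero function and, for every $p\in S_0$, the two functions
\[
\min\{\dist_Y(p\to\cdot),3\Delta\}\qquad\text{and}\qquad-\min\{\dist_Y(\cdot\to p),3\Delta\}.
\]
Each $\varphi\in\Phi$ satisfies $\varphi(y)\le\varphi(x)+\omega(x,y)$ on every edge $(x,y)$ of $G[Y]$.

The later steps define sets $Y_1\supseteq Y_2\supseteq\cdots$. For $u,v\in Y_j$ let
\[
q_j(u,v)=\dist_{Y_j}(u\to v)+\max_{\varphi\in\Phi}\bigl(\varphi(u)-\varphi(v)\bigr).
\]
This function obeys the triangle inequality and is nondecreasing in $j$. The edge inequality gives
\begin{equation}\label{eq:q}
\dist_{Y_j}(u\to v)\le q_j(u,v)\le\dist_{Y_j}(u\lra v).
\end{equation}
The \emph{out-ball} and \emph{in-ball} of radius $t$ around $u$ in $Y_j$ are $\{v:q_j(u,v)\le t\}$ and $\{v:q_j(v,u)\le t\}$.

If $z$ lies on a shortest $u\to v$ path in $G[Y_j]$, the edge inequality shows that $q_j(u,z)$ and $q_j(z,v)$ are at most $q_j(u,v)$. Hence a ball can be computed by a Dijkstra search that expands a vertex only if its label passes the ball's test. Each test takes $O(M)$ time.

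\paragraph{Step $j=1,\dots,a$.}
Put each vertex of $Y_j$ in $S_j$ independently with probability $\min\{1,c\Lambda^{j+1-a}\ln n\}$. Compute both balls of radius $t_{j-1}$ around each sample. \emph{Abort} the call, with no output, as soon as one of these balls has more than $\Lambda^{a-j}$ vertices, or some vertex lies in more than $2M$ of the out-balls or more than $2M$ of the in-balls.

Obtain $Y_{j+1}$ by deleting from $Y_j$ both balls of radius $t_j$ around each sample. In step $a$ every vertex is sampled, so $Y_{a+1}=\emptyset$.

\paragraph{The random choice.}
Choose uniformly among the following $2a+1$ options.
\begin{itemize}
\item Option $0$. Pick a uniform entry $p$ of $S_0$ and output the single piece $\{u\in Y:\dist_Y(p\lra u)\le4\Delta+1\}$.
\item Option $(j,\mathrm{out})$, for $1\le j\le a$. Pick $t$ uniformly from $\{t_j+1,t_j+3,\dots,t_{j-1}-1\}$ and order $S_j$ uniformly at random. Assign each vertex of $Y_j$ to the first sample, if any, whose out-ball of radius $t$ contains it. Call $\textsc{Split}(Y',a-j)$ on each nonempty class $Y'$.
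\item Option $(j,\mathrm{in})$, for $1\le j\le a$. Do the same with in-balls.
\end{itemize}
The recursive calls are valid, since each class lies in a ball with at most $\Lambda^{a-j}$ vertices.

\subsection{Analysis}

\begin{claim}\label{clm:abort}
With high probability, a given call does not abort.
\end{claim}

\begin{proof}
We show by induction on $j$ that, with high probability,
\begin{equation}\label{eq:inv}
\text{every ball of radius $t_{j-1}$ in $Y_j$ has at most $\Lambda^{a-j}$ vertices.}
\end{equation}

Let $j=1$. We treat out-balls; in-balls are symmetric. Fix $v\in Y$ and let $B=\{u:\dist_Y(v\to u)\le\Delta\}$. Write $u\prec p$ if $\dist_Y(u\to p)\le2\Delta<\dist_Y(p\to u)$. This relation is asymmetric.

Suppose that $u,v\in Y_1$ and $q_1(v,u)\le\Delta$. Then $u\in B$. Take any $p\in S_0\cap B$. The second function associated with $p$ gives
\[
\min\{\dist_Y(u\to p),3\Delta\}-\dist_Y(v\to p)\le\Delta,
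\]
so $\dist_Y(u\to p)\le2\Delta$. Since $u\in Y_1$, it follows that $u\prec p$.

Now reveal $S_0$ one entry at a time. Let $B'$ be the set of $u\in B$ with $u\prec p$ for all revealed $p\in B$. By the previous paragraph, if $v\in Y_1$ then $B'$ always contains the out-ball of $v$. While $|B'|>\Lambda^{a-1}$, the next entry lies in $B'$ with probability at least $1/\Lambda$. Given that it does, asymmetry shows that at most half of $B'$ remains in expectation. So at most three quarters remain with probability at least $1/3$. After $M$ entries, $|B'|\le\Lambda^{a-1}$ with high probability.

Assume \eqref{eq:inv} for $j$. A vertex $v$ is in the out-ball of $u$ exactly when $u$ is in the in-ball of $v$. Thus $v$ lies in at most $\Lambda^{a-j}\cdot c\Lambda^{j+1-a}\ln n\le M$ sampled balls of each kind in expectation, and in at most $2M$ with high probability. So step $j$ does not abort.

Also with high probability, every ball of radius $t_j$ in $Y_j$ with more than $\Lambda^{a-j-1}$ vertices contains a sample. The center of such a ball is deleted. Balls only shrink under deletions, so \eqref{eq:inv} holds for $j+1$.
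\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:partition}]
The pieces are disjoint by construction. A piece output by option $0$ contains a shortest closed walk through $p$ and each of its vertices. Its roundtrip diameter is therefore at most $2(4\Delta+1)=s$.

In each step $j\ge1$, a vertex is expanded $O(M)$ times. A call therefore takes $\Ot(\Lambda^2\vol(Y))$ time, excluding recursion. Calls at the same depth have disjoint inputs, and the depth is at most $\kappa$. This gives the running time.

Let $C$ be a closed walk in $G[Y]$ of length at most $1$. We prove by induction on $a$ that $\textsc{Split}(Y,a)$ outputs a piece containing $C$ with probability at least
\[
f(a)=(4\kappa+2)^{-a}(2M)^{-a/\kappa}M^{-1}.
\]
Then $\Gamma=1/f(\kappa)$ proves the lemma. The case $a=0$ is trivial.

For $a\ge1$, the call does not abort with probability at least $1/2$. Fix such an outcome of its steps. Let $j$ be the first step that deletes a vertex of $C$, and let $x$ be that vertex.

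If $j=0$, some $p\in S_0$ has $\dist_Y(p\lra x)\le4\Delta$. Option $0$ with this $p$ outputs a piece containing $C$. It is chosen with probability at least $1/((2\kappa+1)M)\ge2f(a)$.

If $j\ge1$, then $C\subseteq Y_j$. By symmetry, assume that $x$ was deleted by an out-ball, and consider option $(j,\mathrm{out})$. Let $\nu(t)$ be the number of $u\in S_j$ with $q_j(u,x)\le t$. Then $\nu(t_j)\ge1$ and $\nu(t_{j-1})\le2M$. By \eqref{eq:q}, a sample whose ball of radius $t$ meets $C$ has $q_j(u,x)\le t+1$. The ball of a sample with $q_j(u,x)\le t-1$ contains all of $C$. Given $t$, the walk is thus assigned to a single class with probability at least $\nu(t-1)/\nu(t+1)$.

The product of these ratios over the $\lceil\kappa/j\rceil$ values of $t$ telescopes to at least $1/(2M)$. By the AM--GM inequality, their average is at least $(2M)^{-j/\kappa}$. The success probability is then at least $(2\kappa+1)^{-1}(2M)^{-j/\kappa}f(a-j)\ge2f(a)$.
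\end{proof}

\section{Regions}\label{sec:regions}

The next lemma is our main new tool. We will use it with $K=k$ and with $K=2k$.

\begin{lemma}[Region Lemma]\label{lem:regions}
Let $2\le K\le2\log n$ be an integer and let $\eta=\sqrt{\log K/K}$. There are an integer $J$ with $2\le J=O(\eta K)$ and a data structure, built in $\Ot(mn^{O(\eta)})$ expected time, that defines for every \emph{root} $w\in V$ nested \emph{regions}
\[
\{w\}=Z_0(w)\subseteq Z_1(w)\subseteq\dots\subseteq Z_K(w).
\]
Given $w$ and $h$, it computes $Z_0(w),\dots,Z_h(w)$ in $\Ot(n^{O(\eta)}\vol(Z_h(w)))$ time.

Put $L_h=c\,n^{(h+J)/K}\ln n$. Call a vertex $y$ \emph{$(h,r)$-rich} if at least $L_h$ roots $w$ satisfy
\[
\dist_{Z_{h+1}(w)}(w\lra y)\le(h+J-2)r.
\]
With high probability, the following hold for all $0\le h<K$.
\begin{description}
\item[Sparsity.] Every vertex lies in $Z_{h+1}(w)$ for $O(L_h)$ roots $w$.
\item[Closure.] Let $C$ be the cycle of an ordered pair, and let $r$ be its length. If $\dist_{Z_h(w)}(w\lra x)\le hr$ for some $x\in C$, then $C\subseteq Z_{h+1}(w)$ or $C$ contains an $(h,r)$-rich vertex.
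\end{description}
\end{lemma}

\subsection{Construction}

Use Lemma~\ref{lem:partition} with $\kappa=\lceil1/\eta\rceil$, and set $J=2s+3$. Then $\Lambda\le n^\eta$ and $J=O(\eta K)$. Since $K\le2\log n$, we have $(4\kappa+2)^\kappa=2^{O(\eta K)}=n^{O(\eta)}$, and hence $\Gamma=\Ot(n^{O(\eta)})$.

The \emph{scales} are the numbers $(1+1/K)^t/(K+s)$ for $t=0,1,\dots$, up to the first one that exceeds $2nW$. We first describe a process that maintains a current region $Z(w)$ for all roots, starting from $Z(w)=\{w\}$. Section~\ref{sec:implicit} implements it without listing the regions.

The process has rounds $h=0,\dots,K-1$, and $Z_{h+1}(w)$ is the value of $Z(w)$ at the end of round $h$. Round $h$ goes through the scales in increasing order. At each scale $\rho$ it repeats the following \emph{step} $\lceil c\Gamma\ln n\rceil$ times.

\begin{enumerate}
\item \textbf{Block.} The \emph{load} of $v$ is the number of roots $w$ with $\dist_{Z(w)}(w\lra v)\le(h+s)\rho$. Choose a set of \emph{blocked} vertices for this step. It contains every vertex of load at least $2L_h$ and no vertex of load less than $L_h$.
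\item \textbf{Partition.} Apply Lemma~\ref{lem:partition} to the unblocked vertices with parameter $\rho$.
\item \textbf{Accept.} A root $w$ \emph{touches} a piece $P$ if $\dist_{Z(w)}(w\lra x)\le h\rho$ for some $x\in P$. Each piece chooses a cutoff $\tau(P)\in\{1,\dots,n\}$ and \emph{accepts} the roots $w\le\tau(P)$ that touch it. The cutoff is chosen so that $P$ accepts at most $4L_h$ roots, and either accepts all roots that touch it or accepts at least $L_h$ roots.
\item \textbf{Grow.} Each root adds to its region all the pieces that accept it.
\end{enumerate}

The total number of steps is $\sigma=\Ot(\Gamma)=\Ot(n^{O(\eta)})$. If $P$ accepts $w$, then the diameter bound for $P$ shows that, after the step,
\begin{equation}\label{eq:accept}
\dist_{Z(w)}(w\lra y)\le(h+s)\rho\qquad\text{for every }y\in P.
\end{equation}

\subsection{Sparsity and Closure}

\begin{proof}[Proof of sparsity]
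Fix $v$ and a round $h$. Within the round, regions only grow and $\rho$ does not decrease. By \eqref{eq:accept}, a root that adds $v$ to its region counts towards the load of $v$ for the rest of the round.

The vertex $v$ can be added only in a step in which its load is less than $2L_h$. In that step it belongs to one piece, so at most $4L_h$ roots add it. Hence at most $6L_h$ roots add $v$ in round $h$. Since $L_{h+1}/L_h=n^{1/K}\ge\sqrt2$, the total up to round $h$ is at most $1+6\sum_{g\le h}L_g=O(L_h)$.
\end{proof}

\begin{proof}[Proof of closure]
Fix $C$ and $h$, and let $\rho$ be the smallest scale with $\rho\ge r$. We first observe that
\begin{equation}\label{eq:round}
\text{any distance that is at most $(h+s)\rho$ is at most $(h+J-2)r$.}
\end{equation}
If $r\ge1$, then $\rho\le(1+1/K)r$ and $(h+s)(1+1/K)\le h+2s+1=h+J-2$. If $r=0$, then $(h+s)\rho<1$, and every distance below $1$ is zero.

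Consider the steps of round $h$ at scale $\rho$. If a vertex of $C$ is blocked in one of them, its load is at least $L_h$. By \eqref{eq:round}, it is $(h,r)$-rich.

In any step in which no vertex of $C$ is blocked, a piece contains $C$ with probability at least $1/\Gamma$, conditioned on the past. So, except with probability $n^{-c}$, either a vertex of $C$ is blocked in some step, or some step produces a piece $P\supseteq C$. Take a union bound over the at most $n^2$ cycles and the $K$ rounds.

Suppose that $P\supseteq C$, and let $w$ be any root satisfying the hypothesis. Then $w$ touches $P$. If $P$ accepts $w$, we get $C\subseteq Z_{h+1}(w)$. Otherwise $P$ accepts at least $L_h$ other roots. By \eqref{eq:accept} and \eqref{eq:round}, every vertex of $P$ is then $(h,r)$-rich.
\end{proof}

\subsection{Running Time}\label{sec:implicit}

The data structure stores only the pieces and cutoffs of every step, with a pointer from each vertex to its piece. This suffices to \emph{replay} the process for a single root $w$. For each step in turn, run Dijkstra to and from $w$ in $G[Z(w)]$. Look up the piece $P$ of every vertex within roundtrip distance $h\rho$, and add $P$ if $w\le\tau(P)$. A replay that ends with the region $Z$ takes $\Ot(\sigma\vol(Z))$ time. This gives the query bound in Lemma~\ref{lem:regions}.

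It remains to choose the blocked vertices and the cutoffs. We estimate the required counts by sampling, in the spirit of Cohen~\cite{Coh97}. In round $h$, let $\pi=n^{-(h+J)/K}$, so that $\pi L_h=c\ln n$.

\paragraph{Blocking.}
Sample each root independently with probability $\pi$ and replay the sampled roots. Block $v$ if at least $\frac32c\ln n$ of them count towards its load. By Chernoff bounds, with high probability this blocks all vertices of load at least $2L_h$ and none of load less than $L_h$.

\paragraph{Cutoffs.}
Once the pieces of the step are fixed, draw a fresh sample at the same rate and replay it. Let $b=\lceil2c\ln n\rceil$. Set $\tau(P)$ to the $b$-th smallest sampled root that touches $P$, or to $n$ if there are fewer than $b$ such roots. With high probability, fewer than $b$ of the first $\lceil L_h\rceil$ roots touching $P$ are sampled. Likewise, at least $b$ of the first $\lfloor4L_h\rfloor$ are sampled, if that many exist. The cutoff is then valid.

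\medskip
The number of steps is polynomial in $n$, so with high probability all these choices are valid. While they are, sparsity gives $\sum_w\vol(Z(w))=O(mL_h)$ throughout round $h$. Replaying one sample therefore takes expected time $\Ot(\pi\sigma mL_h)=\Ot(\sigma m)$. Including the partitions, the total time is $\Ot(\sigma^2m+\sigma m\Lambda^2)=\Ot(mn^{O(\eta)})$. This completes the proof of Lemma~\ref{lem:regions}.

\section{The $k$-Strong Tree Cover}\label{sec:cover}

\subsection{Construction}

Apply Lemma~\ref{lem:regions} with $K=k$, and fix regions that satisfy sparsity and closure. Then sample the hierarchy $A_0\supseteq\dots\supseteq A_k$ \emph{independently} of the regions. The \emph{protected set} of a root $w$ at level $i$ is
\[
\Pi_i(w)=Z_{\max\{0,\,i-J+1\}}(w)\subseteq Z_i(w).
\]

\paragraph{Filtering.}
Suppose that the radii $R_{i+1},\dots,R_{k-1}$ are known, and let $w\in\Pi\subseteq X$. Put $X_k=X$, and for $j=k-1,\dots,i+1$ put
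\[
X_j=\Pi\cup\{v\in X_{j+1}:\dist_{X_{j+1}}(w\lra v)<R_j(v)\}.
\]
Define $\Trim_i(w,X,\Pi)=X_{i+1}$. This operation is \emph{monotone}: enlarging $X$ or $\Pi$ can only enlarge each $X_j$. This follows by induction, because distances in a larger set are no longer.

\paragraph{Clusters and radii.}
Set $R_k\equiv\infty$ and process the levels $i=k-1,\dots,0$. For a root $w$, define its \emph{core} and its \emph{cluster} by
\[
\Core_i(w)=\Trim_i\bigl(w,Z_i(w),\Pi_i(w)\bigr),\qquad
\Cl_i(w)=\Trim_i\bigl(w,Z_{i+1}(w),\Pi_i(w)\bigr).
\]
These sets are defined for all roots, but we compute them only for the centers of level $i$. For each such center $w$, we output the tree-pair $T(w)$ formed by shortest-path trees into and out of $w$ in $G[\Cl_i(w)]$. We then set
\[
R_i(v)=\min\Bigl\{R_{i+1}(v),\ \min_{w\in A_i\setminus A_{i+1}}\dist_{\Core_i(w)}(w\lra v)\Bigr\}.
\]
The radii are measured in the cores, while the trees are built in the clusters. The extra round of growth in a cluster is what allows us to apply closure.

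\subsection{Strong Stretch}

\begin{lemma}\label{lem:rich}
With high probability, for all $h$ and $r$, every $(h,r)$-rich vertex $y$ satisfies $h+J<k$ and $R_{h+J}(y)\le(h+J-2)r$.
\end{lemma}

\begin{proof}
A rich vertex can exist only if $L_h\le n$, which forces $h+J<k$. For each $y$ and each such $h$, take the $\lceil L_h\rceil$ roots $w$ with the smallest values of $\dist_{Z_{h+1}(w)}(w\lra y)$, breaking ties by index. This set does not depend on $r$ or on the hierarchy. It misses $A_{h+J}$ with probability at most $\exp(-L_hn^{-(h+J)/k})=n^{-c}$.

Let $w$ be a member of this set with level $j\ge h+J$. Then $Z_{h+1}(w)\subseteq\Pi_j(w)\subseteq\Core_j(w)$. If $y$ is $(h,r)$-rich, it follows that
\[
R_{h+J}(y)\le R_j(y)\le\dist_{Z_{h+1}(w)}(w\lra y)\le(h+J-2)r.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:survive}
Let $w\in\Pi\subseteq X\subseteq X'$, and let $C\subseteq X'$ be a cycle of length $r$ through $x$. Suppose that $D=\dist_{\Trim_i(w,X,\Pi)}(w\lra x)$ is finite, and that $D+r<R_j(y)$ for all $y\in C$ and all $j\ge i+2$. Then $\Trim_i(w,X',\Pi)$ contains $\Trim_i(w,X,\Pi)$ and every $y\in C$ with $D+r<R_{i+1}(y)$.
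\end{lemma}

\begin{proof}
By monotonicity, every set $X'_j$ in the computation of $\Trim_i(w,X',\Pi)$ contains $\Trim_i(w,X,\Pi)$. If $C\subseteq X'_{j+1}$, we can walk from $w$ to $x$, around $C$, and back to $w$ inside $X'_{j+1}$. So $\dist_{X'_{j+1}}(w\lra y)\le D+r$ for all $y\in C$. By induction, $C$ passes all filters with $j\ge i+2$. The last filter keeps the stated vertices.
\end{proof}

\begin{lemma}\label{lem:stretch}
If the conclusion of Lemma~\ref{lem:rich} holds, the output is a $k$-strong tree cover.
\end{lemma}

\begin{proof}
Fix $(u,v)$. Let $C$ be its cycle, let $r$ be the length of $C$, and let $Q$ be the $u\to v$ part of $C$. Following~\cite{CL26}, we treat the two parts of $C$ differently. Put $e(y)=0$ for $y\in Q$, and $e(y)=1$ for the other vertices of $C$.

Let $i<k$ be the largest level at which some $x\in C$ satisfies $R_i(x)\le(i-e(x))r$. Such a level exists because $u$ is a center at some level, so $R_0(u)=0$. By maximality,
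\begin{equation}\label{eq:max}
R_j(y)>(j-e(y))r\qquad\text{for all }y\in C\text{ and }i<j\le k.
\end{equation}
In particular $R_i(x)<R_{i+1}(x)$. Hence some center $w$ of level $i$ satisfies
\[
D:=\dist_{\Core_i(w)}(w\lra x)\le(i-e(x))r.
\]

Since $\Core_i(w)\subseteq Z_i(w)$, closure applies with $h=i$. An $(i,r)$-rich vertex $y\in C$ would have $R_{i+J}(y)\le(i+J-2)r$, contradicting \eqref{eq:max}. Therefore $C\subseteq Z_{i+1}(w)$.

We now apply Lemma~\ref{lem:survive}. For $j\ge i+2$ and $y\in C$, inequality \eqref{eq:max} gives $R_j(y)>(i+1)r\ge D+r$. If $e(y)\le e(x)$, it also gives
\[
R_{i+1}(y)>(i+1-e(x))r\ge D+r.
\]
Thus $\Cl_i(w)$ contains $\Core_i(w)$ and $Q$. If $e(x)=1$, it contains all of $C$.

If $e(x)=0$, the path $Q$ passes through $x$. If $e(x)=1$, follow $Q$ and then go once around $C$. In both cases $G[\Cl_i(w)]$ contains a walk from $u$ to $v$ through $x$ of length $\dist_G(u\to v)+e(x)r$. Insert a detour of length $D$ from $x$ to $w$ and back. The two trees of $T(w)$ are shortest-path trees, so
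\[
\dist_{T(w)}(u\to w)+\dist_{T(w)}(w\to v)\le\dist_G(u\to v)+e(x)r+D\le\dist_G(u\to v)+(k-1)r.\qedhere
\]
\end{proof}

\subsection{Overlap}

\begin{lemma}\label{lem:overlap}
Fix a vertex $v$ and a level $i$, and consider the centers $w$ of level $i$.
\begin{enumerate}
\item The expected number of them with $v\in\Cl_i(w)\setminus\Pi_i(w)$ is at most $n^{1/k}$.
\item The expected number of them with $v\in\Pi_i(w)$ is $O(\log n)$.
\end{enumerate}
With high probability, both numbers are $O(n^{1/k}\log n)$.
\end{lemma}

\begin{proof}
By sparsity, $v\in\Pi_i(w)$ holds for $O(n^{i/k}\log n)$ roots $w$. Each lies in $A_i$ independently with probability $n^{-i/k}$. This proves the second part, with a Chernoff bound for its tail. For $i=k-1$, the first part follows in the same way from $\mathbb E|A_{k-1}|=n^{1/k}$.

Let $i<k-1$, and condition on $A_{i+2},\dots,A_k$. Since the regions are fixed, this determines $R_{i+2},\dots,R_k$. It therefore determines
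\[
d(w)=\dist_{\Core_{i+1}(w)}(w\lra v)
\]
for every root $w$. Sort the roots outside $A_{i+2}$ by $d(w)$, breaking ties by index.

Suppose that $w$ has level $i$ and $v\in\Cl_i(w)\setminus\Pi_i(w)$. Then $v$ passed the last filter. That filter was applied to the set $\Trim_{i+1}(w,Z_{i+1}(w),\Pi_i(w))$, which is contained in $\Core_{i+1}(w)$ by monotonicity. Hence $d(w)<R_{i+1}(v)$. On the other hand, every center $w'$ of level $i+1$ satisfies $R_{i+1}(v)\le d(w')$. So $w$ precedes all centers of level $i+1$ in the sorted order.

Under the conditioning, the levels of the roots outside $A_{i+2}$ are independent. For each such root, level $i$ is at most $n^{1/k}$ times as likely as level $i+1$. The number of level-$i$ centers before the first level-$(i+1)$ center is thus dominated by a geometric random variable with mean $n^{1/k}$.
\end{proof}

\subsection{Running Time}

For a center $w$ of level $i$, we request its regions up to $Z_{i+1}(w)$ and run $O(k)$ Dijkstra searches inside that set. This takes $\Ot(n^{O(\eta)}\vol(Z_{i+1}(w)))$ time, where $\eta=\sqrt{\log k/k}$. By independence and sparsity, the expected cost of level $i$ is
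\[
\Ot(n^{O(\eta)})\cdot n^{-i/k}\sum_{w\in V}\vol(Z_{i+1}(w))
=\Ot\bigl(n^{O(\eta)}\,m\,n^{J/k}\bigr)=\Ot(mn^{O(\eta)}).
\]
Summing over the levels, and using Lemmas~\ref{lem:rich}, \ref{lem:stretch} and~\ref{lem:overlap}, proves Theorem~\ref{thm:main}.

\section{Spanners, Distance Oracles and Routing Schemes}

\begin{proof}[Proof of Corollary~\ref{cor:spanner}]
The spanner is the union of the tree-pairs. Its number of edges is at most twice the sum of the overlaps. Adding the strong bounds for $(u,v)$ and $(v,u)$ gives roundtrip stretch $2k-1$.

For the oracle, each vertex keeps a hash table of the tree-pairs containing it, with its distances to and from the root and its two parent pointers. A query $(u,v)$ scans the table of $u$ and returns the shortest route $u\to w\to v$ through the root $w$ of a tree-pair that also contains $v$. The proof of Lemma~\ref{lem:stretch} bounds the length of one such route. The parent pointers report it in time linear in its number of edges.
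\end{proof}

\subsection{Short Labels and $O(k)$ Query Time}

To prove Theorem~\ref{thm:routing}, we let the regions grow twice per level. The first growth reaches the destination $v$. The second captures the cycle from the center that $v$ chooses.

\paragraph{Construction.}
Apply Lemma~\ref{lem:regions} with $K=2k$, and let $\Pi_i(w)=Z_{\max\{0,\,2i-J+2\}}(w)$. Define $\Core_i(w)$, $\Mid_i(w)$ and $\Cl_i(w)$ as $\Trim_i(w,X,\Pi_i(w))$ with $X=Z_{2i}(w)$, $Z_{2i+1}(w)$ and $Z_{2i+2}(w)$, respectively. The radii and tree-pairs are defined from the cores and clusters as before. The \emph{pivot} $p_i(v)$ is a center $w$ of level $i$ that minimizes $\dist_{\Mid_i(w)}(w\lra v)$, provided that the minimum is finite.

The cluster at level $i$ still starts from the same region as the core at level $i+1$. So the proof of the first part of Lemma~\ref{lem:overlap} is unchanged. A vertex now lies in $\Pi_i(w)$ for $O(n^{(2i+1)/(2k)}\log n)$ roots. Hence all overlaps are $\Ot(n^{1/k})$ with high probability. The time analysis gains only a factor $n^{1/(2k)}$.

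In place of Lemma~\ref{lem:rich}, put $j=\lfloor(h+J)/2\rfloor$. If an $(h,r)$-rich vertex $y$ exists, then $L_h\le n$, so $j<k$. Moreover, $L_h\ge cn^{j/k}\ln n$ and $Z_{h+1}(w)\subseteq\Pi_j(w)$. The same proof shows that, with high probability, every such vertex satisfies
\begin{equation}\label{eq:rich2}
R_j(y)\le(h+J-2)r\le(2j-1)r.
\end{equation}

\begin{lemma}\label{lem:pivot}
With high probability, for every ordered pair $(u,v)$ some pivot $p=p_i(v)$ satisfies
\[
\dist_{T(p)}(u\to p)+\dist_{T(p)}(p\to v)\le\dist_G(u\to v)+(2k-2)\dist_G(u\lra v).
\]
\end{lemma}

\begin{proof}
Let $C$ be the cycle of $(u,v)$ and let $r$ be its length. Let $i\ge1$ be the largest level at which some $x\in C$ has $R_i(x)\le(2i-1)r$. If there is no such level, let $i=0$. Then
\begin{equation}\label{eq:max2}
R_j(y)>(2j-1)r\ge(2i+1)r\qquad\text{for all }y\in C\text{ and }i<j\le k.
\end{equation}
For $h\ge2i$ we have $\lfloor(h+J)/2\rfloor>i$. So \eqref{eq:rich2} and \eqref{eq:max2} show that $C$ has no $(h,r)$-rich vertex for these $h$.

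We first find a center $w$ of level $i$ with $\dist_{\Mid_i(w)}(w\lra v)\le2ir$. If $i=0$, then $R_1(v)>0$, so $v$ has level $0$ and we take $w=v$. If $i\ge1$, then $R_i(x)<R_{i+1}(x)$, and we take the center $w$ that attains $R_i(x)$. Closure with $h=2i$ gives $C\subseteq Z_{2i+1}(w)$. By \eqref{eq:max2} and Lemma~\ref{lem:survive}, $\Mid_i(w)$ contains $\Core_i(w)$ and $C$. The distance from $w$ to $v$ and back in it is at most $R_i(x)+r\le2ir$.

It follows that $p=p_i(v)$ exists and that $D=\dist_{\Mid_i(p)}(p\lra v)\le2ir$. Closure with $h=2i+1$ gives $C\subseteq Z_{2i+2}(p)$. Since $D+r\le(2i+1)r$, Lemma~\ref{lem:survive} shows that $\Cl_i(p)$ contains $\Mid_i(p)$ and $C$. Inside this cluster, walk from $u$ to $v$ along $C$, then to $p$, and back to $v$. This walk has length $\dist_G(u\to v)+D$, and $D\le(2k-2)r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:routing}]
The oracle stores the tables from Corollary~\ref{cor:spanner}, together with the pivots. It answers $(u,v)$ by looking up the at most $k$ pivots of $v$ in the table of $u$ and returning the shortest route found.

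For routing, we use the tree-routing schemes of~\cite{FG01,TZ01}, as applied to tree-pairs in~\cite{RTZ08}. In near-linear time they give each vertex of a tree-pair a label and a table of $\Ot(1)$ words. A packet carrying the label of its destination then follows the in-tree to the root and the out-tree to the destination.

Each vertex stores this information, and its distance to the root, for every tree-pair containing it. The label of $v$ lists each pivot $p$ of $v$, the distance $\dist_{T(p)}(p\to v)$, and the label of $v$ in $T(p)$. The source evaluates these at most $k$ routes and selects the shortest. Lemma~\ref{lem:pivot} gives $(2k-1)$-strong stretch for both structures.
\end{proof}

\end{document}
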